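\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm, totalheight=25cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\def\R{{\mathbb R}}
\def\Si{\Sigma}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\F{{\mathcal F}}
\def\geo{\partial X}
\def\ora{\overrightarrow}
\def\CAT{\text{CAT}}
\def\pr{\operatorname{pr}}

\title{Rank rigidity for Euclidean polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Rank Rigidity Conjecture for piecewise Euclidean manifolds and pseudomanifolds of every dimension. We also prove it for all dimensionally homogeneous Euclidean polyhedra when the group satisfies the duality condition. The main step shows that an unbounded group acting minimally on the ideal boundary of a Euclidean polyhedron contains a rank one isometry, unless the polyhedron is a building.
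\end{abstract}

\section{Introduction}

The Rank Rigidity Conjecture asks whether the theorem of Ballmann \cite{B85} and Burns--Spatzier \cite{BS} on manifolds of higher rank holds for singular spaces (see \cite{Ballmann}, \cite{BBu}, \cite{CS}).

\begin{conj}[Rank Rigidity]\label{conj}
Let $X$ be a locally compact, geodesically complete $\CAT(0)$ space. Let $\Ga$ be a group of isometries which acts properly and cocompactly, or satisfies the duality condition. Then $\Ga$ contains a rank one isometry, or $X$ is a symmetric space or a Euclidean building of rank at least two, or $X$ splits as a nontrivial product.
\end{conj}

An isometry has {\em rank one} if it has an axis which bounds no flat half-plane. Two points $\xi,\eta\in\geo$ are {\em dual} if $\ga_ko\to\xi$ and $\ga_k^{-1}o\to\eta$ for some $\ga_k\in\Ga$ and $o\in X$. The {\em duality condition} requires the two ends of every geodesic line to be dual.

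For Hadamard manifolds with the duality condition the conjecture is due to Eberlein and Heber \cite{EH}. Ballmann and Brin treated cocompact polyhedra of dimension two \cite{BB2} and cocompact Euclidean polyhedra of higher rank and dimension three \cite{BB3}. Caprace and Sageev settled the case of cube complexes \cite{CS}. Stadler proved rigidity for spaces of higher rank without $3$-flats \cite{St0}, and for spaces in which every geodesic lies in a $k$-flat, $k\geq2$, and some periodic $k$-flat bounds no flat half-space \cite{St}. To our knowledge the conjecture has remained open for Euclidean polyhedra of dimension at least four, even for piecewise Euclidean manifolds.

One step of our argument resembles the proof of Tits' Center Conjecture for buildings of exceptional type by Ramos-Cuevas \cite{RC}, which builds on \cite{LRC}. That proof rests on two principles \cite[Lemmas 4.2--4.4]{RC}: a piece of a sphere together with an antipode spans a larger piece, and the resulting local information propagates along segments. In a counterexample, which has no small invariant subsets, these principles are applied repeatedly until the links contain more than their dimension permits. We use analogues of these two principles in the case of a minimal action on $\geo$. A half-circle in a link and an antipode span a circle (Lemma~\ref{lem:circle}). Hence branching propagates along whole lines in flat planes (Lemma~\ref{lem:propagate}), and enough such lines exceed the dimension of $X$ (Lemma~\ref{lem:count}).

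In the following theorems $X$ is a geodesically complete $\CAT(0)$ Euclidean polyhedron of dimension $n\geq2$, and $\Ga$ is a group of isometries preserving its cell structure. We call $X$ {\em dimensionally homogeneous} if all maximal cells have dimension $n$. We call it a {\em pseudomanifold} if all links of positive dimension are connected and every $(n-1)$-cell is a face of exactly two $n$-cells. This holds if $X$ is a topological manifold.

\begin{thm}\label{thm:manifold}
Let $X$ be a pseudomanifold and let $\Ga$ act properly and cocompactly. Then $\Ga$ contains a rank one isometry or $X$ splits as a nontrivial product.
\end{thm}

\begin{thm}\label{thm:duality}
Let $X$ be dimensionally homogeneous and let $\Ga$ satisfy the duality condition. Then $\Ga$ contains a rank one isometry, or $X$ is a Euclidean building, or $X$ splits as a nontrivial product.
\end{thm}

Both depend on the next result, which needs neither homogeneity nor cocompactness.

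\begin{thm}\label{thm:minimal}
If $\Ga$ has unbounded orbits and acts minimally on $\geo$, then $\Ga$ contains a rank one isometry or $X$ is a Euclidean building.
\end{thm}

We do not settle the cocompact case for polyhedra which are not pseudomanifolds. For dimensionally homogeneous ones, Theorem~\ref{thm:duality} reduces it to the question whether a proper cocompact action satisfies the duality condition.

Several ideas are borrowed. Lemma~\ref{lem:strip} is a nonsmooth form of the completeness of nullity leaves \cite{HN}, proved by an argument familiar from \cite{Ca}. The enlargement of an angle in Lemma~\ref{lem:good} is inspired by \cite{EH}. The use of recurrence for the Liouville measure follows \cite{BB2}. Symmetric subsets as a source of rigidity are due to Lytchak \cite{Ly} and are also central to Stadler's work. Section~\ref{sec:sym} gives a direct polyhedral proof of the version that we need.

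\tableofcontents

\section{Preliminaries}

\subsection{$\CAT(0)$ spaces}

Our general reference is \cite{BH}. We write $xy$ for a segment, $x\xi$ for a ray, and $\ora{xy},\ora{x\xi}$ for their directions in the link $\Si_x$. Points of a link at distance $\geq\pi$ are {\em antipodes}. Links are $\CAT(1)$, so a geodesic of length $\pi$ in a link is determined by an initial subsegment and its endpoint. A {\em plane} is an isometrically embedded Euclidean plane. A triangle is flat as soon as equality holds in the comparison at one angle or at one inner point of a side \cite[II.2.9--10]{BH}.

The ideal boundary $\geo$ carries the cone topology. Two of its points are {\em opposite} if a line joins them. A subset of $\geo$ is {\em symmetric} if it contains all points opposite to any of its points.

The Busemann function $b_\xi$ is convex, and its derivative in a direction $v\in\Si_x$ is $-\cos\angle(v,\ora{x\xi})$. Therefore
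\begin{equation}\label{eq:mono}
\text{the angle between $\dot c(t)$ and $\ora{c(t)\xi}$ is nondecreasing along every geodesic $c$.}
\end{equation}
A ray along which $b_\xi$ decreases at unit speed ends at $\xi$.

\subsection{Euclidean polyhedra}

A {\em Euclidean polyhedron} is a connected locally finite complex of convex Euclidean polytopes, of finitely many isometry types, with its length metric. From now on $X$, $n$ and $\Ga$ are as in the introduction. Cells are open cells.

Let $x$ lie in the cell $Z$, with tangent space $T_Z$ and normal link $L_Z$. Near $x$ the space $X$ is isometric to $T_Z\times\operatorname{Cone}(L_Z)$. We write directions at $x$ as $u+s\nu$, with $u\in T_Z$, $\nu\in L_Z$ and $s\geq0$. For $s>0$ the antipodes of $u+s\nu$ are the directions $-u+s\nu'$ with $d(\nu,\nu')\geq\pi$. A direction tangent to $Z$ has only one antipode. Thus geodesics do not branch while they stay in one cell, and the same holds in links. Geodesics in links can be extended.

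If $Z$ is maximal, the map $\log_x:X\to T_Z$, $z\mapsto d(x,z)\,\ora{xz}$, is $1$-Lipschitz. It is isometric on every flat convex set containing $x$.

A plane $\Pi$ is tiled by its two-dimensional intersections with closed cells. These are convex polygons, and the interior of each tile lies in one cell.

On bounded sets the distance is a minimum, over finitely many chains of cells, of minimal sums of Euclidean distances. It is therefore semialgebraic, and so is every set defined by a first order formula in terms of distances and cells. We use the dimension theory of semialgebraic sets \cite{BCR}.

We call a cell $Z$ {\em wide} if there are $\nu_1,\nu_2\in L_Z$ with $d(\nu_1,\nu_2)>\pi$ and $\nu_2$ not isolated. Here different components are at distance $\infty$. We need three known results.

\begin{thm}[Charney--Lytchak \cite{CL}]\label{thm:CL}
A $\CAT(0)$ Euclidean polyhedron of dimension $n\geq2$ is a Euclidean building if every $(n-1)$-cell is a face of at least two $n$-cells, the links of positive dimension are connected, and the one-dimensional links have diameter $\pi$.
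\end{thm}

In particular, $X$ is a building if it has no wide cell.

\begin{thm}[Lytchak \cite{Ly}]\label{thm:Ly}
Let $L$ be a finite-dimensional geodesically complete $\CAT(1)$ space. Suppose that it has a nonempty proper closed subset which contains all antipodes of its points. Then $L$ is a spherical join or a building.
\end{thm}

\begin{lem}[Ballmann {\cite[III.3.1--2]{Ballmann}}]\label{lem:closing}
If a line in $X$ bounds no flat half-plane and has dual ends, then $\Ga$ contains a rank one isometry.
\end{lem}

\subsection{Duality}

The next two lemmas are standard (compare \cite[III.1]{Ballmann}). Let $D(\xi)$ be the set of points dual to $\xi$. Duality is a closed symmetric relation, and it is $\Ga$-invariant in each variable separately.

A {\em gate} is a pair $(B,B')$ of disjoint open balls. A geodesic {\em passes through} it if it meets $B$ and later $B'$.

\begin{lem}\label{lem:approx}
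Let $\Ga$ have unbounded orbits and act minimally on $\geo$. Then any two points of $\geo$ are dual. For every line $\ell$ and every gate there are lines $\ell_k\to\ell$ which pass through $\Ga$-translates of the gate at times tending to $-\infty$.
\end{lem}
\proof
By minimality the limit set is $\geo$. So $D(\xi)$ is nonempty for every $\xi$, and hence equals $\geo$.

Let $m$ be a line through the gate with $m(0)\in B$. Choose $\ga_k$ with $\ga_ko\to\ell(-\infty)$ and $\ga_k^{-1}o\to m(\infty)$. For fixed $T$ the segments from $\ga_km(0)$ to $\ell(T)$ converge to $\ell|_{(-\infty,T]}$, and their images under $\ga_k^{-1}$ converge to $m|_{[0,\infty)}$. Extend them to lines and let $T\to\infty$ diagonally.
\qed

\begin{lem}\label{lem:symmetric}
If $\Ga$ satisfies the duality condition and does not act minimally, then $\geo$ has a nonempty proper closed symmetric subset.
\end{lem}
\proof
We first show that $D(\eta)=\overline{\Ga\xi}$ whenever $\xi$ and $\eta$ are opposite. One inclusion is the duality condition. For the other, take $o$ on a line from $\xi$ to $\eta$, and let $\ga_ko\to\zeta$ and $\ga_k^{-1}o\to\eta$. On the first unit segment from $o$ towards $\ga_k^{-1}o$ the mean slope of $b_\xi$ tends to $1$, and afterwards the slope is at least this mean. Applying $\ga_k$, we see that the Busemann function of any limit of $\ga_k\xi$ decreases at unit speed along $o\zeta$. Thus $\ga_k\xi\to\zeta$.

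Let $M\neq\geo$ be a minimal closed invariant set. Choose $\xi\in M$ and $\eta$ opposite to $\xi$, and put $M'=\overline{\Ga\eta}=D(\xi)$. By minimality $D(\xi_1)=M'$ for all $\xi_1\in M$, so the points opposite to $M$ lie in $M'$. A line starting at a point of $M'$ is a limit of lines starting at points of $\Ga\eta$, and these end in $D(\eta)=M$. So the points opposite to $M'$ lie in $M$. Hence $M\cup M'$ is closed and symmetric.

Suppose that $M\cup M'=\geo$. The link at a point of an $n$-cell is connected, so some direction there points both to $M$ and to $M'$. A ray in the opposite direction ends in $M\cap M'$, whence $M\subset M'$. Every point of $M'$ is opposite to a point of $M\subset M'$, and so lies in $M$. Thus $M=\geo$, a contradiction.
\qed

\section{Parallel fields}\label{sec:parallel}

A segment $xz$ has break points $x=y_0,\dots,y_m=z$, lying in cells $Z_i$, and its open pieces $(y_{i-1},y_i)$ lie in cells $C_i$. Let $u_i$ be the unit direction of the $i$-th piece. At an inner break point $y_i$ the vectors $u_i$ and $u_{i+1}$ have the same $T_{Z_i}$-component, and neither is tangent to $Z_i$.

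The pair $(x,z)$ is {\em stable} if $x$ and $z$ lie in maximal cells and this sequence of cells is constant near $(x,z)$. Stable pairs form an open dense semialgebraic set (locally), on which the break points vary continuously.

For a stable pair let $P(x,z)\subset T_{Z_0}$ be the space of all $w_0$ which extend to a sequence
\begin{equation}\label{eq:tuple}
w_i\in T_{Z_i},\qquad w_i-w_{i-1}\in\R u_i\qquad(1\leq i\leq m).
\end{equation}
The vectors $w_1,\dots,w_{m-1}$ are determined by $w_0$ and depend linearly on it. The space $P(x,z)$ contains $v=\ora{xz}$. Its dimension is upper semicontinuous, and it varies continuously where the dimension is constant. If $(x,y)$ is also stable and $y\in xz$, then $P(x,z)\subset P(x,y)$. We write $S(x,z)$ for the set of unit vectors in $P(x,z)$ orthogonal to $v$.

\begin{lem}\label{lem:P}
Let $(x,z)$ be stable.
\begin{enumerate}
\item[(i)] If $w\in S(x,z)$, then $d(x+tw,z)^2=d(x,z)^2+t^2$ for small $|t|$.
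\item[(ii)] Suppose that $xz$ is a side of a flat parallelogram whose other side at $x$ has direction $w$. Then $w\in P(x,z)$, and for small $t\geq0$ the parallel segment from $x+tw$ has inner break points $y_i+tw_i$.
\end{enumerate}
\end{lem}
\proof
(i) Choose $w_m\perp u_m$. We have $\langle w_i,u_i\rangle=\langle w_i,u_{i+1}\rangle$, so the trapezoids between the points $y_i$ and $y_i+tw_i$ fit together to a rectangle with sides $d(x,z)$ and $|t|$. This gives the upper bound, and $\log_x$ gives the lower bound.

(ii) By stability, nearby parallel segments run through the same cells. In each $C_i$ they keep constant distance from $xz$, so they have direction $u_i$. The displacements of the break points therefore satisfy \eqref{eq:tuple}.
\qed

\medskip
Let $r$ be the minimum of $\dim P$ over all stable pairs. A stable pair with $\dim P=r$ is {\em regular}. This is an open condition.

\begin{lem}\label{lem:strip}
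Let $(x,y)$ be regular, and let the closed ball of radius $\delta$ about $x$ lie in the cell of $x$. Let $c$ be any ray from $x$ through $y$, and let $w\in S(x,y)$. Then $c$ is the central ray of a flat half-strip of width $2\delta$ tangent to $w$.
\end{lem}
\proof
Let $C$ be the cell of $x$, and let $z$ lie on $c$ beyond $y$. The function $f_z(x')=d(x',z)^2-|x'-x|^2$ on $C$ is convex, $C^1$ and semialgebraic. It is affine on a segment exactly when the triangle spanned by the segment and $z$ is flat. We claim that $f_z$ is affine on $C\cap(x+P(x,y))$.

Since $P$ is continuous on regular pairs, we may perturb $z$ and $y$. So we may assume that $(x',z)$ is stable for all $x'$ in an open dense subset of $C$. By Lemma~\ref{lem:P}(i), the Hessian of $f_z$ then has a kernel of dimension at least $r$ on an open dense set. Hence the image of $\nabla f_z$ has dimension at most $\dim C-r$. If $f_z$ agrees at $x'$ with its tangent plane at $x$, then the triangle $(x,x',z)$ is flat, and $x'-x\in P(x,y)$ by Lemma~\ref{lem:P}(ii). Now Lemma~\ref{lem:convex} proves the claim.

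Thus the triangles $(x-\delta w,x+\delta w,z)$ are flat. As $z$ tends to infinity along $c$, they subconverge to the half-strip.
\qed

\medskip
A {\em window} is a gate $(U,U')$ such that all pairs in $\overline U\times\overline{U'}$ are regular. We fix one window $(U,U')$ and $\delta>0$ such that the $\delta$-neighborhoods $(U_\delta,U'_\delta)$ still form a window. Let $R$ be the diameter of $U_\delta\cup U'_\delta$, and put $\alpha=\delta/R$.

\begin{lem}\label{lem:triangle}
Let $c$ be a ray from $x\in U$ through $y\in U'$. Let $w\in S(x,y)$ and $l>R$. Then there is a flat isosceles triangle with apex $x$, altitude $c|_{[0,l]}$ and base of length $2\alpha l$, whose tangent plane at $x$ contains $w$.
\end{lem}
\proof
Put $v=\dot c(0)$ and $E=\operatorname{span}(v,w)$. We construct a $1$-Lipschitz path $z(s)$, $|s|\leq\alpha l$, with $z(0)=c(l)$ and $\log_xz(s)=lv+sw$. Since $\log_x$ is $1$-Lipschitz, such a path is a geodesic and spans a flat triangle with $x$.

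Suppose that it has been constructed between $0$ and $s$. By convexity of the distance, $xz(s)$ contains a point $y'\neq z(s)$ within $\delta$ of $y$. We have $E\subset P(x,y')$: for $s=0$ by assumption, and otherwise by Lemma~\ref{lem:P}(ii) applied in the triangle $(x,z(0),z(s))$. Extend $xz(s)$ to a ray and apply Lemma~\ref{lem:strip}. We obtain a flat disc of radius $\delta$ about $z(s)$ which $\log_x$ maps isometrically into $E$. So the path can be prolonged by $\delta$.
\qed

\begin{lem}\label{lem:transport}
Let $(x,y)$ and $(x',y')$ be regular pairs lying in this order on a geodesic. For each $w\in S(x,y)$ choose a two-dimensional flat convex set which contains $x$, is tangent to $w$ there, and contains $x'y'$ in its interior. Let $Tw$ be its unit normal to the geodesic at $x'$, on the side of $w$. Then $T$ is the restriction of a linear isometry, and it maps $S(x,y)$ onto $S(x',y')$.
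\end{lem}
\proof
By Lemma~\ref{lem:P}(ii), $Tw\in S(x',y')$. For small $t$ the map $\log_x$ sends $x'+t\,Tw$ to $\log_xx'+tw$. So $T$ does not decrease distances. Both sets are unit spheres of dimension $r-2$. A map of a compact metric space to itself which does not decrease distances is a surjective isometry.
\qed

\section{Symmetric subsets}\label{sec:sym}

In this section $X$ is dimensionally homogeneous, and no group is involved. Our aim is the following statement.

\begin{prop}\label{prop:sym}
If $X$ has a wide cell and $\geo$ has a nonempty proper closed symmetric subset $A$, then $X$ splits as a nontrivial product.
\end{prop}

\subsection{First integrals}

A {\em first integral} is a function $f$ on the set of all directions which is uniformly Lipschitz on the links, takes equal values at antipodes, and is constant along geodesics. It assigns a value $f(xz)$ to each segment, and
\begin{equation}\label{eq:lip}
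|f(xz)-f(x'z)|\leq \mathrm{const}\cdot\angle_z(x,x').
\end{equation}
Hence asymptotic rays have the same value, and $f$ defines a continuous function on $\geo$.

A segment is {\em straight} if it runs through $n$-cells and crosses only $(n-1)$-cells.

\begin{lem}\label{lem:parallel}
Let $\varphi(x,v)$ be a function on the unit tangent vectors of the $n$-cells. Suppose that it is $1$-Lipschitz in $v$ and constant along straight segments. Then on each $n$-cell $C$ it is a function $\varphi_C(v)$ of $v$ alone.
\end{lem}
\proof
Suppose that straight segments of length $l$ in the direction $v$, issuing from nearby points $x,x'\in C$, span a parallelogram with a straight diagonal. Comparing both sides with the diagonal gives $|\varphi(x,v)-\varphi(x',v)|\leq\pi\, d(x,x')/l$. Taking $l$ small shows that $\varphi$ is locally Lipschitz in $x$. Almost every $(x,v)$ is tangent to a straight ray, and then $l$ can be arbitrarily large for $x'$ close to $x$. So the derivative in $x$ vanishes almost everywhere.
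\qed

\medskip
Let $\varphi_C$ be any continuous function on the unit sphere of $T_C$. We call a subspace $E\subset T_C$ {\em round} if $\varphi_C$ is invariant under $O(E)$, acting trivially on $E^\perp$. A {\em block} is a maximal round subspace of dimension at least two.

\begin{lem}\label{lem:blocks}
If $E$ and $N$ are round and not orthogonal, and $\dim E\geq2$, then $E+N$ is round. Hence distinct blocks are orthogonal, and each round subspace is contained in or orthogonal to any given block.
\end{lem}
\proof
Fix the component orthogonal to $E+N$. It suffices to show that every nonempty compact subset of $E+N$ which is invariant under $O(E)$ and $O(N)$ meets $E$. Choose a point $e+u$ in it, with $e\in E$ and $u\perp E$, such that $|e|$ is maximal. If $u\neq0$, there is a unit vector $a\in N$ with $\langle a,u\rangle\neq0$ and $\pr_Ea\neq0$. Using $O(E)$ we may assume that $e\perp a$. The reflection in $a^\perp$ changes the $E$-component to $e-2\langle a,u\rangle\pr_Ea$, which is longer than $e$.
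\qed

\medskip
A cell $Z$ is {\em branching} if it is wide, or if it is an $(n-1)$-cell which is a face of at least three $n$-cells. A {\em transition} is a linear isometry $T_C\to T_{C'}$ between tangent spaces of $n$-cells, of one of two kinds. Either $C$ and $C'$ have a common branching face $Z$, and it is any isometry fixing $T_Z$ pointwise. Or they have a common $(n-1)$-dimensional face which is not branching, and it is the parallel transport across this face.

\begin{lem}\label{lem:integral}
Let $f_C$ be even Lipschitz functions on the unit spheres of the spaces $T_C$, invariant under all transitions. Then they define a first integral.
\end{lem}
\proof
If $Z$ has codimension at least two and is not wide, then $L_Z$ is connected and has diameter $\pi$. By induction on the codimension, any two $n$-cells with a common face $Z$ are therefore related by a product of transitions fixing $T_Z$. The same argument shows that all $n$-cells are related by transitions. So $f$ is well defined and uniformly Lipschitz on the links.

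It remains to compare antipodes $u+s\nu$ and $-u+s\nu'$ at a point of $Z$, where we may assume $s>0$. If $Z$ is branching or has codimension one, a transition maps the first to the negative of the second. Otherwise $\nu$ and $\nu'$ are joined by a geodesic of length $\pi$, whose cone is a half-plane. In the product of $T_Z$ with this half-plane, push the line with the two given directions off $T_Z$. The new line meets only cells of smaller codimension, and far out it has the two given directions. We conclude by induction.
\qed

\subsection{The splitting}

\noindent{\em Proof of Proposition~\ref{prop:sym}.}

{\em Step 1: a first integral.}
Let $A_x\subset\Si_x$ be the set of directions pointing to $A$. It contains all antipodes of its points. Let $\varphi$ be the angular distance from $A_x$.

Let $v,v'$ be antipodes, and let $a\in A_x$ be nearest to $v$. If $a$ is neither equal nor antipodal to $v'$, extend the geodesic from $a$ to $v'$ to length $\pi$. It ends in $A_x$, within $\varphi(v)$ of $v'$. In all cases $\varphi(v')\leq\varphi(v)$, and so $\varphi(v')=\varphi(v)$. By \eqref{eq:mono}, $\varphi$ is nondecreasing along a geodesic and along its reverse. Thus it is a first integral.

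Its zero set in $\geo$ is $A$, because two rays with a common initial direction have a common opposite point. So the functions $\varphi_C$ of Lemma~\ref{lem:parallel} are not constant.

\smallskip
{\em Step 2: invariance under transitions.}
Let $x$ lie in a branching cell $Z$. Fix $u$ and $s>0$, and put $F_\pm(\nu)=\varphi(\pm u+s\nu)$. Then $F_+(\nu)=F_-(\nu')$ for antipodes $\nu,\nu'\in L_Z$. We claim that $F_+$ and $F_-$ equal the same constant.

This is immediate if $L_Z$ is discrete with at least three points. If $Z$ is wide and $L_Z$ is disconnected, the functions are constant on components. Each component contains a pair of antipodes, and the claim follows. If $Z$ is wide and $L_Z$ is connected, then $L_Z$ is neither a join nor a building. By Theorem~\ref{thm:Ly}, each set $\{F_+=c\}\cup\{F_-=c\}$ is empty or all of $L_Z$. So the two functions take at most two values altogether, and the claim follows by connectedness.

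Thus on $\Si_x$ the function $\varphi$ depends only on the $T_Z$-component. Let $C$ be an $n$-cell with face $Z$, and let $v\in T_C$ be a unit vector. Consider segments $x'z$ of fixed small length and direction $v$, where $x'\in C$ tends to $x$. By \eqref{eq:lip}, $\varphi_C(v)$ is the limit of $\varphi(xz)$, and the $T_Z$-component of $\ora{xz}$ tends to that of $v$. So $\varphi_C$ is the same function of the $T_Z$-component for all these cells $C$.

Consequently $\varphi$ is invariant under transitions, and the normal space $N$ of $Z$ in $T_C$ is round. By Lemma~\ref{lem:blocks}, every block contains $N$ or lies in $T_Z$. There is a wide cell, so blocks exist in every $T_C$. They are proper subspaces by Step 1.

\smallskip
{\em Step 3: a parallel block.}
By Lemma~\ref{lem:integral}, the sum of $|\pr_Ev|^4$ over all blocks $E$ is a first integral. It equals $1$ exactly when $v$ lies in a block. Choose $\xi\in\geo$ where it equals $1$. For $x$ in an $n$-cell $C$ the direction $\ora{x\xi}$ lies in a block $E_C$, which does not depend on $x$ by continuity.

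We check that every transition $\tau:T_C\to T_{C'}$ maps $E_C$ to $E_{C'}$. For a face which is not branching this is again continuity. For a branching face $Z$, let $x$ tend to a point $y\in Z$. The $T_Z$-component of $\ora{x\xi}$ tends to the $T_Z$-component $u$ of $\ora{y\xi}$. So both $E_C$ and $\tau^{-1}E_{C'}$ contain a unit vector with $T_Z$-component $u$. If these blocks were distinct, one of them would lie in $T_Z$. Then $|u|=1$ and both would contain $u$, which is absurd.

Hence $q(v)=|\pr_{E_C}v|^2$ is a first integral. The function $\omega=\arccos\sqrt q$ is $1$-Lipschitz on the links.

\smallskip
{\em Step 4: the factors.}
Put $d_1(x,y)=d(x,y)\cos\omega(xy)$ and $d_0(x,y)=d(x,y)\sin\omega(xy)$, and let $A_1=\{q=1\}\subset\geo$. We claim that
\[
d_1(x,y)=\max_{\eta\in A_1}\bigl(b_\eta(x)-b_\eta(y)\bigr).
\]
Write $\omega=\omega(xy)$. For $\eta\in A_1$ the slope of $b_\eta$ along $xy$ is at least $-\cos\omega$. If $y$ lies in an $n$-cell, some $\eta\in A_1$ has slope $-\cos\omega$ at $y$, hence everywhere on $xy$ by convexity. For other $y$ the claim follows by continuity.

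So $d_1$ is a pseudometric, and similarly so is $d_0$. Since $d^2=d_1^2+d_0^2$, the space $X$ embeds isometrically in the product of the two quotients. Neither quotient is a point.

Finally let $x,y$ be given with $0<\omega<\frac\pi2$, and let $\eta$ attain the maximum. The triangle $(x,y,\eta)$ has angles $\omega$ and $\pi-\omega$, so it is flat \cite[II.9.3]{BH}. The point $z\in x\eta$ at distance $d_1(x,y)$ from $x$ satisfies $d_0(x,z)=0$ and $d(z,y)=d_0(x,y)$. Hence $d_1(z,y)=0$. For $\omega=0$ or $\frac\pi2$ we can take $z=y$ or $z=x$. Thus the embedding is onto.
\qed

\section{The Rank Rigidity Conjecture}

\subsection{The minimal case}

Assume that $\Ga$ has unbounded orbits and acts minimally on $\geo$. If $X$ has no wide cell, it is a building. If $r=1$, a line through a window bounds no flat half-plane by Lemma~\ref{lem:P}(ii), and Lemmas~\ref{lem:approx} and \ref{lem:closing} give a rank one isometry. So we suppose that $X$ has a wide cell and that $r\geq2$, and we derive a contradiction.

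The argument has three parts. We first show that lines through windows lie in planes, and that these planes can be continued along every branch of every geodesic in them. We then bound the number of directions in which such a plane can meet wide cells. Finally we use minimality to exceed this bound.

\begin{lem}\label{lem:planes}
Let the line $\ell$ contain a regular pair $(x,y)$ with $x=\ell(0)$, and let $w\in S(x,y)$. Then some plane containing $\ell$ is tangent to $w$ at $x$. Moreover, there is such a plane which is a limit of planes $\Pi_k$ containing lines $\ell_k\to\ell$, where $\ell_k$ passes through a $\Ga$-translate of $(U,U')$ at times tending to $-\infty$.
\end{lem}
\proof
Take lines $\ell_k$ as in Lemma~\ref{lem:approx}, and let $x_k=\ell_k(t_k)$ lie in the translate of $U$. Lemma~\ref{lem:triangle} gives triangles with apex $x_k$ and altitude $2|t_k|$ along $\ell_k$. They contain discs about $\ell_k(0)$ of radius tending to infinity. For large $k$ the line $\ell_k$ contains a regular pair close to $(x,y)$. By Lemma~\ref{lem:transport} we can choose the triangles so that their normals at $\ell_k(0)$ converge to $w$. A subsequence converges to the required plane.

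This first assertion applies in particular to the lines $\ell_k$ at $x_k$. So we can repeat the argument with planes in place of triangles.
\qed

\medskip
We call a line in a plane $\Pi$ {\em generic} if it is not parallel to any edge of the tiling. This excludes only countably many directions.

\begin{lem}\label{lem:unique}
If a plane $\Pi'$ contains a generic line of $\Pi$ and a nonempty open subset of $\Pi$, then $\Pi'=\Pi$.
\end{lem}
\proof
The intersection is closed and convex, so it is a union of parallel lines with nonempty interior. A boundary line would meet the interior of a tile. A geodesic of $\Pi$ crossing it there cannot branch, so it would continue in $\Pi'$.
\qed

\medskip
Let $\F$ be the closure of the set of planes which contain a line through a window. A {\em frame} at $\xi\in\geo$ is a $1$-Lipschitz map $g:X\to\R^2$ with the following two properties. Its first coordinate is a Busemann function of $\xi$. Every line starting at $\xi$ lies in a plane of $\F$ on which $g$ is isometric. For $\xi\in\partial\Pi$ we call the pair $(\Pi,\xi)$ {\em good} if some frame at $\xi$ is isometric on $\Pi$.

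Limits of good pairs are good. Indeed, the normalized frames subconverge. If $\xi_k\to\xi$, then every line starting at $\xi$ is a limit of lines starting at $\xi_k$, and the planes containing them subconverge.

\begin{lem}\label{lem:good}
The pair $(\Pi,\xi)$ is good for every $\Pi\in\F$ and every $\xi\in\partial\Pi$.
\end{lem}
\proof
Consider the following statement.
\begin{quote}
$(\ast_\beta)$ If a plane $\Pi$ contains a line $\ell$ through a window, then $(\Pi,\xi)$ is good for all $\xi\in\partial\Pi$ within angle $\beta$ of $\ell(-\infty)$.
\end{quote}
It suffices to prove $(\ast_\pi)$. In proving $(\ast_\beta)$ we may rotate $\ell$ slightly in $\Pi$, so we assume that $\ell$ is generic. By Lemmas~\ref{lem:P}(ii), \ref{lem:planes} and \ref{lem:unique}, $\Pi$ is then a limit of planes $\Pi_k\supset\ell_k$ as in Lemma~\ref{lem:planes}. Let $x_k\in\ga_kU$ and $y_k\in\ga_kU'$ lie on $\ell_k$.

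We first prove $(\ast_0)$. Let $E_k$ be the tangent plane of $\Pi_k$ at $x_k$, with an orthonormal basis whose first vector is tangent to $\ell_k$. Let $g_k$ be $\pr_{E_k}\circ\log_{x_k}$, normalized to vanish at $\ell(0)$. These maps are $1$-Lipschitz and isometric on $\Pi_k$. A subsequence converges to a map $g$ which is isometric on $\Pi$. On a bounded set the first coordinate of $\pr_{E_k}\circ\log_{x_k}$ differs from $d(x_k,\cdot)$ by $O(1/d(x_k,\ell(0)))$. So the first coordinate of $g$ is a Busemann function of $\xi=\ell(-\infty)$.

Let $m$ be a line starting at $\xi$, and fix $T$. The segments from $x_k$ to $m(T)$ converge to $m|_{(-\infty,T]}$. They contain points $y_k'$ with $d(y_k,y_k')\to0$. Now $P$ is uniformly continuous on the window $(U_\delta,U'_\delta)$. By Lemma~\ref{lem:planes}, the segments therefore lie in planes $\Pi_k'\in\F$ whose tangent planes at $x_k$ make angles tending to $0$ with $E_k$. Hence $g$ is isometric on any limit of the $\Pi_k'$. Letting $T\to\infty$, we obtain a plane in $\F$ containing $m$ on which $g$ is isometric. Thus $g$ is a frame.

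Now assume $(\ast_\beta)$. Every line in $\Pi_k$ through $x_k$ within angle $\alpha$ of $\ell_k$ passes through the window $\ga_k(U_\delta,U'_\delta)$. So $(\Pi_k,\xi)$ is good for all $\xi$ within $\beta+\alpha$ of $\ell_k(-\infty)$. Passing to the limit gives $(\ast_{\beta+\alpha})$.
\qed

\medskip
Let $H$ be a half-plane in $\Pi\in\F$. Let $o\in\partial H$, and let $h,\bar h$ be the two directions of $\partial H$ at $o$. The directions of $H$ at $o$ form a half-circle $\Si_oH$ from $h$ to $\bar h$. We denote its initial direction by $a(o,h)\in\Si_h\Si_o$.

\begin{lem}\label{lem:circle}
Let $b$ be an antipode of $a(o,h)$. Let $\rho$ be a generic ray from $o$ into the interior of $H$, with direction sufficiently close to $\bar h$. Then there is $\Pi'\in\F$ such that:
\begin{enumerate}
\item[(i)] $\Pi'$ contains a neighborhood of $o$ in $H$, and a neighborhood in $\Pi$ of every point of $\rho\setminus\{o\}$;
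\item[(ii)] the circle $\Si_o\Pi'$ leaves $h$ in the directions $a(o,h)$ and $b$.
\end{enumerate}
\end{lem}
\proof
Let $v$ be the direction of $\rho$. We may assume that all directions in the arc $(\bar h,v]$ point into the interior of one tile. Follow $\Si_oH$ from $v$ to $h$, and continue in the direction $b$ until the length is $\pi$. This is a geodesic $\sigma$ in $\Si_o$, and it ends at an antipode $v'$ of $v$.

The ray $\rho$ and a ray in the direction $v'$ form a line starting at $\xi=\rho(\infty)$. By Lemma~\ref{lem:good} there are a frame $g$ at $\xi$ and a plane $\Pi'\in\F$ containing this line, such that $g$ is isometric on $\Pi$ and on $\Pi'$.

Let $p\in\rho$ lie in the interior of a tile of $\Pi$. Let $w\in\Si_p\Pi$ and $w'\in\Si_p\Pi'$ have the same image under $g$. Since $g$ is $1$-Lipschitz, $w'$ is an antipode of $-w$, and so $w'=w$. Thus the two planes agree near $p$. Such points $p$ are dense in $\rho$, and $\Pi\cap\Pi'$ is convex. Therefore the planes agree near every point of $\rho\setminus\{o\}$, and their circles at $o$ agree near $v$.

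One half of $\Si_o\Pi'$ runs from $v$ to $v'$ and starts along $\sigma$, so it equals $\sigma$. The other half starts along the arc from $v$ to $\bar h$, where it cannot branch. Hence $\Si_o\Pi'$ contains $\Si_oH$ and has the direction $b$ at $h$.
\qed

\medskip
We say that $H$ is {\em fanned} at $(o,h)$ if $a(o,h)$ has infinitely many antipodes.

\begin{lem}\label{lem:propagate}
If $H$ is fanned at one pair $(o,h)$, then it is fanned at all of them.
\end{lem}
\proof
By Lemma~\ref{lem:circle}, each antipode $b$ of $a(o,h)$ is the initial direction of a half-circle from $h$ to $\bar h$ which completes $\Si_oH$ to a circle. Its direction at $\bar h$ is an antipode of $a(o,\bar h)$, and it determines the half-circle. So $H$ is fanned at $(o,h)$ if and only if it is fanned at $(o,\bar h)$.

For $p\in\partial H$ close to $o$ in the direction $h$, the link $\Si_p$ is the suspension of $\Si_h\Si_o$, and $\Si_pH$ is the meridian through $a(o,h)$. The property is therefore locally constant along $\partial H$.
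\qed

\begin{lem}\label{lem:count}
Let $H_1,\dots,H_k$ be fanned half-planes in $\Pi\in\F$ with pairwise nonparallel boundaries. Suppose that a line $\ell\subset\Pi$ crosses each $\partial H_i$ in the outward direction. Then $k\leq n$.
\end{lem}
\proof
Move $\ell$ parallel to itself until all intersection points of the lines $\partial H_i$ lie strictly on one side of it. Identify $\Pi$ with $\R^2$ so that $\ell(t)=(t,0)$ and this side is the upper one. Number the half-planes by their crossing times, and choose $s_i$ with
\[
s_0<t_1<s_1<\dots<t_k<s_k,
\]
where $\ell(t_i)\in\partial H_i$. Put $x=\ell(s_0)$. Let $Y(y)$ be the semialgebraic set of all $z$ with $d(x,z)=s_k-s_0$ and $y\in xz$.

We say that $y$ has {\em level} $i$ if $d(x,y)=s_i-s_0$ and there is an isometry $j$ from $\R^2$ onto a plane in $\F$ with the following properties. The half-planes $j(H_{i+1}),\dots,j(H_k)$ are fanned, $y=j(s_i,0)$, and, if $i>0$, the segment $xy$ ends with the curve $t\mapsto j(t,0)$. The point $x$ has level $0$. We show by downward induction that $\dim Y(y)\geq k-i$ for all $y$ of level $i$. This is trivial for $i=k$.

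Let $y$ have level $i-1$. Apply Lemma~\ref{lem:circle} to $j(H_i)$ at $o=j(t_i,0)$, with $\bar h$ pointing upwards. The upward ray in $j(\partial H_i)$ crosses all the later boundary lines, so we can choose $\rho$ to cross them as well. For each of the infinitely many antipodes $b$ we obtain a plane in $\F$. We parametrize it by an isometry $j_b$ which agrees with $j$ on the intersection.

The maps $j_b$ and $j$ agree near the points where $\rho$ crosses the later boundary lines. By Lemma~\ref{lem:propagate}, the half-planes $j_b(H_{i+1}),\dots,j_b(H_k)$ are fanned. Also $j_b(t,0)=j(t,0)$ for $t$ slightly smaller than $t_i$. So $y_b=j_b(s_i,0)$ lies on an extension of $xy$ and has level $i$. Different $b$ give different directions at $o$, hence different points $y_b$.

The semialgebraic map which sends $z\in Y(y)$ to the point of $xz$ at distance $s_i-s_0$ from $x$ thus has infinitely many fibers of dimension at least $k-i$. Hence $\dim Y(y)\geq k-i+1$. For $y=x$ we get $k\leq n$.
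\qed

\medskip
\noindent{\em Proof of Theorem~\ref{thm:minimal}.}
Let $Z$ be a wide cell, with $\nu_1,\nu_2\in L_Z$ as in the definition. Take small balls about two points near $Z$ in the normal directions $\nu_1$ and $\nu_2$. They form a gate. Every geodesic through this gate crosses $Z$, with normal directions at distance $>\pi$ of which the outgoing one is not isolated.

By Lemma~\ref{lem:approx}, some segment starting in a window passes through this window and then through the gate. After a small perturbation its endpoints form a stable pair, which is then regular. So there is a window $(W,W')$ all of whose segments cross $Z$ in this way, at the break point $y_j$, say.

For such a segment define a linear form on $P\cap v^\perp$ by $\lambda(w)=\langle w_j,u_j\rangle$, with $w_j$ as in \eqref{eq:tuple}. Consider a plane $\Pi\in\F$ which contains the segment and is tangent to the unit vector $w$. Use coordinates $t$ along the segment and $s$ in the direction $w$. By Lemma~\ref{lem:P}(ii), near $y_j$ the plane meets $Z$ in a line $t=\mathrm{const}+\lambda(w)s$.

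The half-plane from which the segment arrives at this line is fanned. Indeed, for $h=w_j/|w_j|$ the direction $a(y_j,h)$ has a nonzero component in $L_Z$, namely the incoming normal direction. All points of $L_Z$ near the outgoing normal direction are antipodes of the incoming one.

The norm $\|\lambda\|$ is a continuous function on $W\times W'$, and it is not constant. To see this, take a plane tangent to a vector $w$ at which $\lambda$ attains its norm. Rotating the segment slightly in this plane, in the appropriate sense, increases the absolute value of the slope. We can therefore choose $n+1$ smaller windows on which $\|\lambda\|$ has pairwise disjoint ranges.

By repeated use of Lemma~\ref{lem:approx}, some line $\ell$ passes successively through $\Ga$-translates of all these windows. For each unit vector $w$ in the sphere $S$ at the first window, choose a plane $\Pi_w\supset\ell$ tangent to $w$. By Lemma~\ref{lem:transport}, the slopes of the $n+1$ fanned half-planes in $\Pi_w$ are given by linear forms in $w$. These forms have different norms, so for some $w$ their values are pairwise different. This contradicts Lemma~\ref{lem:count}.
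\qed

\medskip
The proof shows that $\Ga$ contains a rank one isometry whenever $X$ has a wide cell.

\subsection{The duality case}

\noindent{\em Proof of Theorem~\ref{thm:duality}.}
By Theorem~\ref{thm:CL} we may assume that $X$ has a wide cell. The duality condition implies that $\Ga$ has unbounded orbits. If $\Ga$ acts minimally on $\geo$, it contains a rank one isometry by the preceding subsection. Otherwise $X$ splits by Lemma~\ref{lem:symmetric} and Proposition~\ref{prop:sym}.
\qed

\subsection{The pseudomanifold case}

Now let $X$ be a pseudomanifold, and let $\Ga$ act properly and cocompactly. Then $X$ is dimensionally homogeneous, and the normal links of $(n-2)$-cells are circles. Remove the wide $(n-2)$-cells and the $(n-3)$-skeleton. What remains is a connected flat manifold $X_0$. Let $V'\subset TX_0$ be the smallest parallel distribution which contains, near each wide $(n-2)$-cell, its normal plane.

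\begin{lem}\label{lem:factor}
If $V'\neq TX_0$, then $X$ splits off a line.
\end{lem}
\proof
Let $e\perp V'$ be a parallel unit field on a small ball $B\subset X_0$. A geodesic of $X_0$ tangent to $e$ is parallel to every wide $(n-2)$-cell that it approaches. So it can leave $X_0$ only through the $(n-3)$-skeleton. The points of $B$ for which this happens lie in countably many affine subspaces of codimension at least two.

Any two of the remaining points are joined by a broken segment avoiding these subspaces. Sliding this path along $e$ shows that the lines through the two points stay at bounded distance. Continuing $e$ along chains of balls, we see that the parallel set of one such line is dense. It is also closed, so it equals $X$. Now apply \cite[II.2.14]{BH}.
\qed

\begin{lem}\label{lem:even}
If $V'=TX_0$, then every nonempty closed invariant subset $M\subset\geo$ is symmetric.
\end{lem}
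\proof
Let $\varphi(x,v)$ be the angular distance from $v$ to the set of directions at $x$ pointing to $M$. This function is $\Ga$-invariant and $1$-Lipschitz in $v$. It is continuous over $X_0$, and it is nondecreasing along all geodesics by \eqref{eq:mono}.

The geodesic flow of $X_0$ is defined almost everywhere and preserves the Liouville measure, which is finite modulo $\Ga$. So $\varphi$ is constant along almost every orbit, and by continuity along every geodesic in $X_0$. By Lemma~\ref{lem:parallel} it is invariant under parallel transport in $X_0$.

Let $Z$ be a wide $(n-2)$-cell, whose link has length $2\pi+\epsilon$. On the universal cover of a neighborhood of $Z$ in $X_0$, the function $\varphi$ becomes a single function on the unit sphere of $T_Z\oplus{\mathbb C}$. A geodesic arriving at $Z$ with velocity $u+se^{i\theta}$ can be continued with velocity $u+se^{i(\theta+t)}$ for every $t\in[0,\epsilon]$. Hence $\theta\mapsto\varphi(u+se^{i\theta})$ is nondecreasing. It is periodic, so it is constant. Thus the normal plane of $Z$ is round, and so are its parallel translates.

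These planes span each $T_C$. By Lemma~\ref{lem:blocks}, $T_C$ is the orthogonal sum of its blocks, and therefore $\varphi_C(-v)=\varphi_C(v)$.

Let $\ell$ be a line with $\xi=\ell(-\infty)\in M$. Choose points $z_k$ in $n$-cells with $d(z_k,\ell(k))\leq1$. Along the segments $\ell(0)z_k$ the mean slope of $b_\xi$ tends to $1$, and hence so does its slope at $z_k$. Since $\varphi$ is even, some $\eta_k\in M$ satisfies $\ora{z_k\eta_k}=-\ora{z_k\xi}$. The slope of $b_{\eta_k}$ at $z_k$ tends to $-1$, and by convexity the same holds uniformly along $\ell(0)z_k$. So $\eta_k\to\ell(\infty)$, and $\ell(\infty)\in M$.
\qed

\medskip
\noindent{\em Proof of Theorem~\ref{thm:manifold}.}
By Lemma~\ref{lem:factor} we may assume that $V'=TX_0$. In particular $X$ has a wide cell. If $\Ga$ acts minimally on $\geo$, it contains a rank one isometry. Otherwise $X$ splits by Lemma~\ref{lem:even} and Proposition~\ref{prop:sym}.
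\qed

\appendix

\section{Convex functions with a small gradient image}

\begin{lem}\label{lem:convex}
Let $f$ be a convex semialgebraic $C^1$ function on an open convex set $C\subset\R^N$, with $\dim\nabla f(C)\leq N-r$. Let $F$ be the set where $f$ agrees with its tangent plane at $x$. If $F\subset x+P$ for an $r$-dimensional subspace $P$, then $F=C\cap(x+P)$.
\end{lem}
\proof
Subtracting the tangent plane, we may assume that $f\geq0$ and $F=\{f=0\}$. Suppose that the conclusion fails. Then $F$ has a boundary point $p$ relative to $C\cap(x+P)$. There is a unit vector $e\in P$ with $\langle y-p,e\rangle\leq0$ for all $y\in F$.

The affine subspace $A=p+\R e+P^\perp$ has dimension $N-r+1$. It meets $F$ only in points $p-te$ with $t\geq0$. Let $B\subset A\cap C$ be a small closed ball about $p$. On $\partial B$ the function $f$ can vanish only in the direction $-e$. So for small $\epsilon>0$ the function $f(y)-\epsilon\langle y-p,e\rangle$ is positive on $\partial B$, while it vanishes at $p$.

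The same holds if $\epsilon e$ is replaced by any nearby vector $e'$ parallel to $A$. Each of these functions has an interior minimum on $B$, where the gradient of $f|_A$ equals $e'$. Thus the orthogonal projection of $\nabla f(C)$ to $\R e+P^\perp$ has nonempty interior. This contradicts the bound on the dimension.
\qed

\end{document}
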